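\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\bc}{\mathbb{C}}
\newcommand{\bh}{\mathbb{H}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cu}{\mathcal{U}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Almost reducibility of analytic circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent An analytic circle diffeomorphism is almost reducible if its analytic conjugates accumulate on a rotation in the analytic topology. We prove that all diffeomorphisms with a given irrational rotation number are almost reducible exactly when Yoccoz's condition $\ch$ holds, and that all those near the rotation are almost reducible exactly when Brjuno's condition holds. For non-Brjuno rotation numbers we give a numerical criterion for almost reducibility.
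\end{abstract}

\maketitle

\section{Introduction}

An orientation preserving real analytic diffeomorphism of the circle with irrational rotation number $\alpha$ is, by Denjoy's theorem, topologically conjugate to the rotation $R_\alpha(x)=x+\alpha$. It is {\em linearisable} if the conjugacy is analytic. Arnold \cite{ArnSma} discovered that this depends on the arithmetic of $\alpha$. Herman \cite{HerCon} proved linearisability for almost every $\alpha$, including every $\alpha$ of bounded type, and the exact conditions were found by Yoccoz.

We work throughout with lifts to the line. Put $S_h=\{z\in\bc:|\im z|<h\}$ and let $\ce(h)$ be the set of injective holomorphic maps $S_h\to\bc$ that commute with $z\mapsto z+1$ and $z\mapsto\bar z$. Fix an irrational $\alpha$ and let $\cu(h)\subset\ce(h)$ consist of the maps with rotation number $\alpha$. Every analytic circle diffeomorphism with rotation number $\alpha$ lies in some $\cu(h)$, and $\cu(h)$ shrinks to $R_\alpha$ as $h\to\infty$. The word {\em conjugate} will mean conjugate by an orientation preserving analytic diffeomorphism. Let $p_n/q_n$ be the convergents of $\alpha$ and let $\cb$ be the set of Brjuno numbers, those with $\sum q_n^{-1}\log q_{n+1}<\infty$.

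\begin{thm}[Yoccoz \cite{YocAna}]
(i) There is an explicit set $\ch\subsetneq\cb$ such that every analytic circle diffeomorphism with rotation number $\alpha$ is linearisable if and only if $\alpha\in\ch$.

(ii) If $\alpha\in\cb$ then all elements of $\cu(h)$ are linearisable for large $h$, and for any $h$ so are those sufficiently close to $R_\alpha$ on $S_h$.

(iii) If $\alpha\notin\cb$ then every $\cu(h)$ contains a non-linearisable map.
\end{thm}

When linearisation fails one can still try to conjugate a map arbitrarily close to the rotation.

\begin{defn}
An analytic circle diffeomorphism $f$ with rotation number $\alpha$ is almost reducible if, for some $h>0$, there is a sequence of conjugates of $f$ that extend holomorphically to $S_h$ and converge uniformly there to $R_\alpha$.
\end{defn}

This is convergence in the usual topology on real analytic maps. Nothing is required of the domains of the conjugating maps.

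In neighbouring problems almost reducibility needs no arithmetic condition. In class $C^1$ it holds for every circle diffeomorphism with irrational rotation number \cite{BGuSmo,NavRap}. In class $C^\infty$ it was proved by Benhenda \cite{BenCir} for a Baire generic $\alpha$, and it is claimed for every irrational $\alpha$ in unpublished work of Avila and Krikorian. See \cite{EMiAlm,ENaHow} for the present state of the smooth theory. In the analytic category, Avila \cite{AviAlm,AviKAM} proved that subcritical one-frequency $SL(2,\br)$ cocycles are almost reducible for every irrational frequency.

For analytic circle diffeomorphisms with $\alpha\in\cb$, part (ii) of Yoccoz's theorem shows that almost reducibility is the same as linearisability. The problem is therefore about $\alpha\notin\cb$, which is the generic case in the sense of Baire. There the failure of linearisation is not an obstruction, and we know of no earlier result that decides the problem for any such $\alpha$. The main result of this paper decides it for all of them.

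\begin{theorem}\label{th:main}
Let $\alpha$ be irrational.

(i) Every analytic circle diffeomorphism with rotation number $\alpha$ is almost reducible if and only if $\alpha\in\ch$.

(ii) There is an $h$ such that every element of $\cu(h)$ is almost reducible if and only if $\alpha\in\cb$.
\end{theorem}

In particular, for each $\alpha\notin\cb$ there are maps arbitrarily close to $R_\alpha$, on an arbitrarily wide strip, that are not almost reducible. The reason is that conjugation cannot always widen the strip on which a map is injective. Theorem~\ref{th:main} is a consequence of:

\begin{theorem}\label{th:width}
Suppose that $\cu(h)$ contains a non-linearisable map, and let $0<b<h$.

(i) Every almost reducible diffeomorphism with rotation number $\alpha$ is conjugate to an element of $\cu(b)$.

(ii) Some element of $\cu(b)$ is conjugate to no element of $\cu(h)$.
\end{theorem}

Indeed, suppose that $\cu(3b)$ contains a non-linearisable map. Then every almost reducible map is conjugate to an element of $\cu(2b)$, while some element of $\cu(b)$ is not. This applies to some $b$ if $\alpha\notin\ch$ and to every $b$ if $\alpha\notin\cb$. The remaining implications in Theorem~\ref{th:main} hold because linearisable maps are almost reducible.

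The obstruction is measured by the size of an annulus around the circle that can be iterated for a long time.

\begin{defn}
Let $f\in\cu(b)$. A map $\chi\in\ce(r)$ with $0<r\leq1/2$ is admissible for $(f,b)$ at level $n$ if $f^j\chi(S_r)\subset S_b$ for $0\leq j\leq3q_n$. Define $M_n(f,b)$ to be the supremum of the $r$ for which an admissible map exists, and put
\[ m_n(b)=\inf_{f\in\cu(b)}M_n(f,b).\]
\end{defn}

Both quantities are non-increasing in $n$ and non-decreasing in $b$. Up to factors independent of $n$, the sequence $M_n(f,b)$ depends only on the conjugacy class of $f$, and it tends to zero exactly when $f$ is not linearisable. Its rate of decay detects almost reducibility.

\begin{theorem}\label{th:crit}
Let $\alpha\notin\cb$ and $f\in\cu(b)$. The following are equivalent.

(i) $f$ is almost reducible.

(ii) For every $h$, $f$ is conjugate to an element of $\cu(h)$.

(iii) For every $h$, $\limsup_{n\to\infty}M_n(f,b)/m_n(h)>0$.
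\end{theorem}

Both possibilities occur near any non-linearisable map.

\begin{theorem}\label{th:dense}
Let $\alpha\notin\cb$ and $0<b<b_1$. Every non-linearisable element of $\cu(b_1)$ is a uniform limit on $S_b$ of elements of $\cu(b)$ that are not almost reducible. It is also a uniform limit on $S_b$ of elements of $\cu(b)$ that are almost reducible and not linearisable.
\end{theorem}

The idea of the proofs is as follows. On an annulus of size comparable to $M_n$ there is a coordinate in which orbits follow the rotation for $q_n$ steps with error $O(1/q_n)$. Using the exterior maps of P\'erez-Marco \cite{PerFix} we construct such a coordinate that reaches outside a prescribed strip. All orbits near the edge of the annulus then leave the strip within $q_n$ steps. This has two consequences. Firstly, $m_n(h_1)/m_n(h_2)\to0$ whenever $h_1<h_2$ and $m_n(h_2)\to0$. Secondly, the dynamics inside the annulus can be replaced by that of any map with sufficiently larger $M_n$, at the cost of a small perturbation on the strip. Repeating this replacement with nearly extremal maps produces a map that decays faster, along a subsequence, than anything in $\cu(h)$.

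Building a map one scale at a time is also the strategy of Yoccoz's non-linearisable examples \cite{YocAna}. The method here uses no renormalisation, and $m_n(h)$ is never computed in terms of $\alpha$.

\section{The sequence $M_n$}\label{sec:seq}

In this section we prove the basic properties of $M_n$ and relate it to coordinates in which $f$ is close to the rotation. We write $p/q=p_n/q_n$ when the level $n$ is understood, and $D(w,r)$ for an open disk. Periodic means of period one. The constants in $O(\cdot)$ and the letter $C$ are absolute unless stated otherwise. Koebe's theorems are used as in \cite{PomBou}.

For $0\leq j<q$ we have $|j\alpha-jp/q|<1/q$. Hence, modulo one, these points $j\alpha$ are $2/q$-dense, and at most $\ell q+3$ of them lie in any interval of length $\ell$.

\subsection{Univalent maps of a strip}

Put $\kappa(b)=\min(b/8,1/2)$.

\begin{lemma}\label{th:koebe}
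(i) Bounded values of $\chi(0)$ define a relatively compact set of $\chi\in\ce(r)$ for locally uniform convergence. The set $\cu(h)$ is compact, and its elements tend to $R_\alpha$ uniformly on each fixed strip as $h\to\infty$.

(ii) There is $\eta(r)>0$ such that $\chi(S_r)\supset S_{\eta(r)}$ for all $\chi\in\ce(r)$.

(iii) Let $\chi\in\ce(r)$. If $D(w,\tau)\subset S_r$ and $\tau\leq1/2$ then $\tau|\chi'(w)|\leq2$. If $r\leq1/2$ then $\chi(S_{\kappa(b)r})\subset S_b$.
\end{lemma}
\begin{proof}
Since $\chi'(x)=1$ for some real $x$, the distortion theorem bounds $|\chi'|$ above and below on smaller strips. With the theorem of Hurwitz and the one-quarter theorem this gives compactness and (ii). The rotation number is continuous, and an injective entire map commuting with $z\mapsto z+1$ is a translation, so (i) follows.

The set $\chi(D(w,\tau))$ contains a disk of radius $\tau|\chi'(w)|/4$ and no two points that differ by one. This proves the first part of (iii). The growth theorem then gives $|\im\chi(x+iy)|\leq4|y|\chi'(x)\leq8|y|/r$ for $|y|\leq r/2$.
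\end{proof}

Every $f\in\cu(h)$ is minimal on $\br/\bz$, and by compactness it is {\em uniformly minimal}: given $\delta>0$ there is $k=k(h,\delta)$ such that each orbit segment $x,f(x),\dots,f^k(x)$ meets each arc of length $\delta$. Such an arc therefore has measure at least $1/(k+1)$ for the invariant probability measure of $f$.

\begin{lemma}\label{th:basic}
(i) Let $f\in\cu(b)$, $g\in\cu(h)$ and $\Theta\in\ce(a)$ satisfy $\Theta f=g\Theta$ on $\br$. Then $M_n(g,h)\geq\kappa(a)\kappa(h)M_n(f,b)$ for all $n$.

(ii) For $b<b'$ there are $\epsilon_n=\epsilon_n(b,b')>0$ such that $M_n(f,b)\leq M_n(g,b')$ whenever $f,g\in\cu(b')$ and $|f-g|\leq\epsilon_n$ on $S_{b'}$.

(iii) For $b,\delta>0$ there is $a>0$, independent of $n$, with the following property. If $\chi\in\ce(r)$ is admissible for $(f,b)$ at level $n$ and $r\max_{\br}\chi'\geq\delta$, then $M_n(f,b)\geq a$.

(iv) A map $f\in\cu(b)$ is non-linearisable if and only if $M_n(f,b)\to0$.
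\end{lemma}
\begin{proof}
(i) Let $\chi\in\ce(r)$ be admissible for $(f,b)$. Applying Lemma~\ref{th:koebe}(iii) twice, the maps $\Theta f^j\chi$ with $j\leq3q$ are defined on $S_{\kappa(a)r}$ and send $S_{\kappa(h)\kappa(a)r}$ into $S_h$. There they equal $g^j\Theta\chi$ by analytic continuation.

(ii) The elements of $\cu(b')$ are uniformly Lipschitz on $S_{(b+b')/2}$. So for small $\epsilon_n$, if the $f$-orbit of a point stays in $S_b$ for $3q$ steps, its $g$-orbit stays in $S_{(b+b')/2}$.

(iii) The image of $\chi$ contains a disk $D$ of radius $\delta/4$ centred on $\br$. By uniform minimality and the uniform Lipschitz bound, there is $a\in(0,1/2]$ such that every point of $S_a$ enters $D+\bz$ without first leaving $S_b$. It then stays in $S_b$ for $3q$ more steps, so the identity of $S_a$ is admissible.

(iv) If $f$ is linearisable then $M_n(f,b)$ is bounded below, by (i) applied to $R_\alpha$. Conversely, if it is bounded below then by Lemma~\ref{th:koebe}(ii) some strip $S_a$ has all its forward images in $S_b$. The maps $f^j-j\alpha$ then form a relatively compact subset of $\ce(a)$. Any limit $H$ of their Ces\`aro averages is holomorphic, commutes with $z\mapsto z+1$ and satisfies $Hf=H+\alpha$. The zeros of $H'$ in $\br/\bz$ form a finite $f$-invariant set, so there are none.
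\end{proof}

\subsection{A good coordinate}

\begin{defn}
A chart for $f$ at level $n$, of height $\rho$ and constant $\Lambda\geq1$, is a map $P\in\ce(\rho)$ such that the function $E=P^{-1}fP-\id-\alpha$ on $\br$ extends holomorphically to $S_\rho$ with
\[ \int_0^1|E(x+iy)|\,dx\leq\Lambda q^{-2},\quad |y|<\rho.\]
We call $E$ the error of the chart.
\end{defn}

The restriction of a chart to a narrower strip is again a chart. The next lemma turns the integral bound into a bound along orbits.

\begin{lemma}\label{th:shadow}
Let $v\geq0$ be a continuous periodic subharmonic function on $S_\rho$ with $\int_0^1v(x+iy)\,dx\leq A$ for $|y|<\rho$, and let $1/q\leq\tau\leq1/4$. Then $v\leq A/\tau$ on $S_{\rho-\tau}$. If $w_0\in S_{\rho-2\tau}$, $k\leq q$ and $|w_j-w_0-j\alpha|\leq\tau$ for $0\leq j<k$, then
\begin{equation}\label{eq:sum}
\sum_{j<k}v(w_j)\leq9qA.
\end{equation}
If moreover $9qA\leq\tau$ and $G:S_\rho\to\bc$ satisfies $|G(w)-w-\alpha|\leq v(w)$, then
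\begin{equation}\label{eq:shadow}
|G^j(w_0)-w_0-j\alpha|\leq9qA,\quad0\leq j\leq q.
\end{equation}
\end{lemma}
\begin{proof}
The value of $v$ at a point is at most its mean over the surrounding disk of radius $\tau$. This gives the first bound. Modulo one, the disks $D(w_j,\tau)$ lie in a horizontal band of width $4\tau$ and cover each point at most $4\tau q+3\leq7\tau q$ times. The sum in (\ref{eq:sum}) is thus at most $7\tau q\cdot4\tau A/\pi\tau^2\leq9qA$. Finally (\ref{eq:shadow}) follows from (\ref{eq:sum}) by induction on $j$.
\end{proof}

\begin{cor}\label{th:chartM}
Let $P$ be a chart for $f\in\cu(h)$ of height $\rho\leq1$ and constant $\Lambda$, with image in $S_h$. If $q\rho\geq144\Lambda$ then $P|_{S_{\rho/2}}$ is admissible for $(f,h)$. In particular $\rho\leq2M_n(f,h)$.
\end{cor}
\begin{proof}
Put $F=\id+\alpha+E$ and $\tau=\rho/16$. Three applications of (\ref{eq:shadow}) with $v=|E|$ show that $F$-orbits starting in $S_{\rho/2}$ stay in $S_{\rho-2\tau}$ for $3q$ steps. On that strip $fP=PF$ by analytic continuation.
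\end{proof}

For the converse it is enough to iterate a single disk. Let $u$ be the homeomorphism of $\br$ given by Denjoy's theorem, so that $uf=u+\alpha$, and let $\mu=du$ be the invariant measure.

\begin{proposition}\label{th:chart}
There are absolute constants $C_0$ and $\Lambda_0$ with the following property. Let $\chi_0,\dots,\chi_{3q}$ be univalent on the unit disk, real and increasing on $(-1,1)$, and satisfy $\chi_{j+1}=f\chi_j$ on that interval. Suppose that
\[ \sigma=\mu\bigl(\chi_0[-\tfrac1{20},\tfrac1{20}]\bigr)\]
lies between $C_0/q$ and $1$. Then $f$ has a chart of height $\sigma/64$ and constant $\Lambda_0$.
\end{proposition}
\begin{proof}
Consider the analytic diffeomorphism $H=q^{-1}\sum_{j<q}(f^j-j\alpha)$ of $\br$. The periodic function $\id-u$ has variation at most $2$ over a period, and $H-u$ is its Birkhoff average of length $q$. The Denjoy--Koksma inequality \cite{HerCon} therefore gives
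\begin{equation}\label{eq:dk}
|H-u-{\rm const}|\leq2/q.
\end{equation}
We will show that $P=H^{-1}$ is the required chart.

For $0\leq i\leq2q$ the map $H_i=H\chi_i=q^{-1}\sum_{j<q}(\chi_{i+j}-j\alpha)$ extends to the unit disk. On $D=D(0,1/20)$ the distortion theorem gives $|\chi_j'(z)/\chi_j'(0)-1|\leq1/2$. Since the numbers $\chi_j'(0)$ are positive, the same inequality holds for $H_i$. By (\ref{eq:dk}), $H_i$ sends the real diameter of $D$ to an interval whose length is within $4/q$ of $\sigma$. Hence $H_i$ is injective on $D$, its image has diameter $O(\sigma)$, and for large $C_0$ it contains $D(H_i(0),\sigma/7)$.

By (\ref{eq:dk}) again, the centres $H_i(0)$ with $i<q$ are $O(1/q)$-dense modulo one, so these disks and their integer translates cover $S_{\sigma/8}$. The formulae $P=\chi_iH_i^{-1}$ agree on overlaps and extend $P$ to $S_{\sigma/8}$, with $|\arg P'|\leq\pi/3$. A strip is convex, so $P\in\ce(\sigma/8)$. Moreover
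\begin{equation}\label{eq:length}
\int_0^1|P'(x+iy)|\,dx\leq2\re\int_0^1P'(x+iy)\,dx=2.
\end{equation}

Put $F=HfP$ and $e_j=F^j-\id-j\alpha$ for $0\leq j\leq q$. On $\br$ we have $|e_j|\leq4/q$ by (\ref{eq:dk}). The formulae $F^j=H_{i+j}H_i^{-1}$ extend $e_j$ to $S_{\sigma/8}$, where $e_j=O(\sigma)$. The three lines theorem and Cauchy's estimate now give
\[ e_j=O\bigl((\sigma/q)^{1/2}\bigr)\ \text{ on }S_{\sigma/16},\qquad e_j'=O\bigl((\sigma q)^{-1/2}\bigr)\ \text{ on }S_{\sigma/32}.\]
The product of these two bounds is $O(1/q)$, and we use this to improve the bound on $e_q$. Since $F^q$ and $F^j$ commute,
\[ e_q(F^jw)-e_q(w)=e_j(F^qw-p)-e_j(w),\quad w\in S_{\sigma/64}.\]
The right side is $O(1/q)$, and the left side is $e_q(w+j\alpha)-e_q(w)+O(1/q)$. The points $j\alpha$ are $2/q$-dense, so $e_q(w+x)-e_q(w)=O(1/q)$ for all real $x$. The mean of $e_q$ along a horizontal line equals its mean along $\br$, which is $O(1/q)$. Thus $e_q=O(1/q)$ on $S_{\sigma/64}$.

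The definition of $H$ gives $Hf-H=(f^q-\id)/q$. As $|q\alpha-p|<1/q$, the error $E=e_1$ satisfies
\[ qE(w)=P(F^qw-p)-P(w)+O(1/q),\qquad F^qw-p-w=O(1/q).\]
By the distortion theorem $|E|\leq Cq^{-2}(|P'|+1)$ on $S_{\sigma/64}$, and (\ref{eq:length}) completes the proof.
\end{proof}

\begin{cor}\label{th:Mchart}
If $f\in\cu(h)$ and $qM_n(f,h)\geq22C_0$, then $f$ has a chart of height $M_n(f,h)/1500$ and constant $\Lambda_0$.
\end{cor}
\begin{proof}
Take an admissible $\chi\in\ce(r)$ with $r>M_n(f,h)/2$. The circle is covered by at most $11/r$ arcs $[x-r/20,x+r/20]$, so the image under $\chi$ of one of them has measure at least $r/11$. Apply Proposition~\ref{th:chart} to $\chi_j(z)=f^j\chi(x+rz)$.
\end{proof}

The hypothesis of Corollary~\ref{th:Mchart} always holds at high levels.

\begin{proposition}\label{th:denjoy}
For every $h>0$, $q_nm_n(h)\to\infty$.
\end{proposition}
\begin{proof}
Fix a large $Y$. In this proof constants may depend on $h$ but not on $f\in\cu(h)$. Let $J$ be a shortest interval with $\mu(J)=Y/q$, and let $I$ be the concentric interval twenty times as long. No interval of length $|J|$ has measure greater than $Y/q$, so $\mu(I)\leq20Y/q$. The intervals $I_j=f^j(I)$, $0\leq j\leq3q$, therefore cover each point of the circle $O(Y)$ times. By uniform minimality their lengths tend to zero as $n\to\infty$. Hence
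\begin{equation}\label{eq:squares}
\sum_{j\leq3q}|I_j|^2\to0
\end{equation}
uniformly in $f$.

For $\im z>0$ and an interval $K=[x_1,x_2]$ let $\theta_K(z)=\arg\frac{z-x_2}{z-x_1}$ be the angle that $K$ subtends at $z$. If $\theta_K(z)\geq\pi/4$ then $z$ is within $2|K|$ of $K$. The function
\[ L(z,x)=\log\frac{f(z)-f(x)}{z-x}\]
is holomorphic and bounded on a fixed neighbourhood of the real diagonal, and it is real for real arguments. So for short $K$ and $\theta_K(z)\geq\pi/4$,
\[ \theta_{f(K)}(f(z))-\theta_K(z)=\im\bigl(L(z,x_2)-L(z,x_1)\bigr)=O(|K|\im z)=O(|K|^2).\]
On the upper half of the disk with diameter $I$ we have $\theta_I>\pi/2$. By (\ref{eq:squares}) and induction, for large $n$ its points satisfy $\theta_{I_j}(f^jz)\geq\pi/4$ for all $j\leq3q$. Thus the disk stays in $S_h$ for $3q$ steps, and these iterates are univalent on it.

Proposition~\ref{th:chart} applies with $\sigma=Y/q$. By Lemma~\ref{th:koebe}(iii) the resulting chart, restricted to height $\kappa(h)Y/64q$, has image in $S_h$. Corollary~\ref{th:chartM} gives $qM_n(f,h)\geq\kappa(h)Y/128$, and $Y$ was arbitrary.
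\end{proof}

\noindent{\em Notes.}
\begin{enumerate}
\item[1.] The use of the average $H$ as an approximate linearisation goes back to Herman \cite{HerCon}.
\item[2.] Proposition~\ref{th:denjoy} is a form of the complex Denjoy lemma of Yoccoz \cite{YocAna}, see also \cite{PerQua}. We included a proof to make the uniformity in $f$ explicit. The angle estimate is the method of Poincar\'e neighbourhoods, as used by de Faria and de Melo \cite{FMeRig}.
\end{enumerate}

\section{Exterior maps}\label{sec:ext}

The charts of Section~\ref{sec:seq} may have very thin image. We now construct charts whose image reaches outside a given strip. Let $\bh$ be the upper half plane. A {\em curve} will mean the lift of a Jordan curve that winds once around $\bc/\bz$.

\begin{defn}
Let $f\in\ce(h)$ and $0\leq b<h$. An exterior pair for $f$ at height $b$ consists of an injective holomorphic map $\phi:\bh\to\bh$ commuting with $z\mapsto z+1$, and a map $g\in\ce(h-b)$ with the same rotation number as $f$, such that

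(i) $\phi(\bh)$ contains $\{\im z>b\}$ and omits a point $z_0$ with $\im z_0=b$,

(ii) $f\phi=\phi g$ on $\{0<\im w<h-b\}$.
\end{defn}

The Schwarz lemma in the coordinate $e^{2\pi iw}$, applied to $\phi$ and to $\phi^{-1}$, shows that (i) implies
\begin{equation}\label{eq:schwarz}
\im w\leq\im\phi(w)\leq\im w+b,
\end{equation}
so (ii) makes sense. Along the ray $z_0+iy$, $y>0$, the function $\im\phi^{-1}$ tends to $0$ at one end and to $\infty$ at the other. Hence this ray meets the image under $\phi$ of every curve in $\bh$.

The following lemma is P\'erez-Marco's construction \cite{PerFix} of an invariant continuum and of the circle map induced on its complement. The continuation step is an argument of Ghys and Herman \cite{GhyTra,HerAre}. We give a proof of the form that we need.

\begin{lemma}\label{th:ext}
Every $f\in\cu(h)$ has an exterior pair at every height $b<h$.
\end{lemma}
\begin{proof}
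First note that exterior pairs pass to limits. Suppose that $f_k\to f$ in $\ce(h)$ and that $(\phi_k,g_k)$ is a pair for $f_k$ at height $b_k\to b<h$. By (\ref{eq:schwarz}) and Lemma~\ref{th:koebe}(i), after adding integers to $\phi_k$ and taking a subsequence, $\phi_k$ and $g_k$ converge, $\phi_k^{-1}$ converges on $\{\im z>b\}$, and the omitted points converge modulo one. By the theorem of Hurwitz and the continuity of the rotation number, the limit is a pair for $f$ at height $b$.

There are real $t_k\to0$ such that $f+t_k$ has rotation number of bounded type. So it is enough to treat $f\in\ce(h)$ with such a rotation number. The pair $(\id,f)$ has height $0$, hence there is a pair $(\phi,g)$ of greatest height $b'\leq b$. Suppose that $b'<b$. By Herman's theorem $g$ is linearisable, so it has an invariant curve $\gamma\subset\{0<\im w<b-b'\}$ on which it is conjugate to the rotation. Then $\Gamma=\phi(\gamma)$ is an $f$-invariant curve. Its greatest height $b''$ is less than $b$ by (\ref{eq:schwarz}), and greater than $b'$ because $\Gamma$ meets the ray above $z_0$.

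Let $\phi_1$ map $\bh$ conformally onto the region above $\Gamma$, commuting with $z\mapsto z+1$. It satisfies (i) at height $b''$. The injective map $f$ preserves the region between $\Gamma$ and its mirror image, so it sends points of $S_h$ above $\Gamma$ to points above $\Gamma$. Thus $\phi_1^{-1}f\phi_1$ is defined on $\{0<\im w<h-b''\}$ and extends by reflection to an element of $\ce(h-b'')$. On $\br$ it is topologically conjugate to $f|_\Gamma$, so it has the right rotation number. This contradicts the choice of $b'$.
\end{proof}

\begin{proposition}\label{th:hole}
There is an absolute constant $\Lambda_1$ with the following property. Let $0<b<h$ and put
\[ s=\frac{\kappa(h-b)\,m_n(h-b)}{300000}.\]
If $n\geq n_0(b,h)$ then every $f\in\cu(h)$ has a chart $P$ of constant $\Lambda_1$ and some height $\rho$, with image in $S_h$, such that $\im P>b$ on a disk $D(w_*,s)\subset S_\rho\cap\bh$.
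\end{proposition}
\begin{proof}
Take an exterior pair $(\phi,g)$ at height $b$, so that $g\in\cu(h-b)$. Put $r=200s$. By Proposition~\ref{th:denjoy} we may assume that $qr$ is as large as we please. By Corollary~\ref{th:Mchart} and Lemma~\ref{th:koebe}(iii), $g$ has a chart $Q$ of height $r$ and constant $\Lambda_0$ with image in $S_{h-b}$. Let $E_Q$ be its error. For $w\in S_{r/2}$ put
\[ c(w)=\phi Q(w+ir/2),\qquad F(w)=w+\alpha+E_Q(w+ir/2).\]
The map $c$ is injective, and by (\ref{eq:schwarz}) it takes values in $S_h\cap\bh$. Lemma~\ref{th:shadow} and Cauchy's estimate give, for $w\in S_{r/4}$ and $0\leq j\leq q$,
\begin{equation}\label{eq:Fj}
F^j(w)=w+j\alpha+O(1/q),\quad(F^j)'(w)=1+O(1/qr),\quad f^jc(w)=cF^j(w).
\end{equation}
Thus $c$ is a good coordinate on a collar. We extend it, approximately, across the whole region enclosed by the collar.

Let $W\subset S_h$ be the region between the curve $c(\br)$ and its mirror image. Let $\zeta:W\to S_t$ be a conformal isomorphism onto a strip, commuting with $z\mapsto z+1$ and $z\mapsto\bar z$. The lower half of $S_{r/2}$ is sent by $c$ into $W$, and there $\chi=\zeta c-it$ has real boundary values on $\br$. By reflection $\chi\in\ce(r/2)$. The distortion theorem gives
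\begin{equation}\label{eq:chi}
|\chi''/\chi'|\leq C/r,\qquad|\chi'(w)|\leq C\chi'(\re w)\quad\text{on }S_{r/4}.
\end{equation}
In particular $\int_0^1|\chi'(w+x)|\,dx\leq C$ there.

Let $W'\subset W$ be the region between $c(\br-ir/16)$ and its mirror image. By (\ref{eq:Fj}) the first $q$ images of its boundary lie in $W$. Since $f$ is injective on $W$, induction shows that $f^j(\overline{W'})\subset W$ for $0\leq j\leq q$. Define
\[ \Psi=\frac1q\sum_{j<q}(\zeta f^j-j\alpha)\quad\text{on }\overline{W'}.\]
On the band $B=\{-r/8\leq\im w\leq-r/16\}$ put
\[ \psi=\Psi c=it+\frac1q\sum_{j<q}(\chi F^j-j\alpha).\]

\begin{lemma}\label{th:riem}
On $B$, $\psi'(w)=1+O(1/qr)$ and $\im\psi(w)=t+\im w+O(1/q)$.
\end{lemma}
\begin{proof}
The segments $w+jp/q+[0,1/q]$ with $0\leq j<q$ tile $w+[0,1]$ modulo one. By (\ref{eq:Fj}), $F^j(w)$ is within $O(1/q)$ of each point $w'$ of the $j$th segment. So (\ref{eq:chi}) gives
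\[ (\chi F^j)'(w)=\chi'(w')\bigl(1+O(1/qr)\bigr),\qquad\im\chi F^j(w)=\im\chi(w')+O(|\chi'(w')|/q).\]
Integrate over each segment and sum over $j$. The lemma follows, since the mean of $\chi'$ along $w+[0,1]$ is $1$, the mean of $\im\chi$ is $\im w$, and the mean of $|\chi'|$ is bounded.
\end{proof}

By Lemma~\ref{th:riem}, $\Psi$ maps the upper boundary of $W'$ homeomorphically onto a graph at height $t-r/16+O(1/q)$. This graph lies in $\bh$, because each $\zeta f^j$ sends $\overline{W'}\cap\bh$ into $\bh$. By symmetry and the argument principle on $W'/\bz$, $\Psi$ is a conformal isomorphism from $W'$ onto the region between the graph and its mirror image. Put $\rho=t-r/15$, which is positive since $\im\psi>0$ on $B$, and let $P=\Psi^{-1}|_{S_\rho}$.

The sum defining $\Psi$ telescopes, so the error of $P$ is
\[ E=q^{-1}(\zeta f^q-\zeta-q\alpha)\circ\Psi^{-1}.\]
This is holomorphic on a neighbourhood of the closure of $S_\rho$. For $w\in B$, (\ref{eq:Fj}) and (\ref{eq:chi}) give
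\[ |E(\psi(w))|=q^{-1}|\chi F^q(w)-\chi(w)-q\alpha|\leq Cq^{-2}\bigl(\chi'(\re w)+1\bigr).\]
By Lemma~\ref{th:riem} the line $\br+i\rho$ lies in $\psi(B)$, and $x\mapsto\re\psi^{-1}(x+i\rho)$ has derivative close to one. Hence $\int_0^1|E(x+i\rho)|\,dx\leq\Lambda_1q^{-2}$ for an absolute constant $\Lambda_1$. The mean of $|E|$ along $\br+iy$ is an even convex function of $y$, so $P$ is a chart.

It remains to find the disk. The ray above the omitted point $z_0$ meets the curve $c(\br-3ir/32)$, say at $c(w_0)=z_0+iy_0$. The map $c$ is univalent on $D(w_0,r/4)$ and omits $z_0$, so $r|c'(w_0)|/16\leq y_0$. By the growth theorem $|c-c(w_0)|<y_0$, and hence $\im c>b$, on the disk $D(w_0,r/100)\subset B$. Put $w_*=\psi(w_0)$. By Lemma~\ref{th:riem} the image of this disk under $\psi$ contains $D(w_*,r/200)$, which lies in $S_\rho\cap\bh$. There $P=c\psi^{-1}$.
\end{proof}

The first application is that the extremal rate depends strictly on the strip.

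\begin{cor}\label{th:gain}
If $0<h_1<h_2$ and $m_n(h_2)\to0$, then $m_n(h_1)/m_n(h_2)\to0$.
\end{cor}
\begin{proof}
For large $n$ choose $f_n\in\cu(h_2)$ with $M_n(f_n,h_2)\leq2m_n(h_2)$. Apply Proposition~\ref{th:hole} with $h=h_2$ and $b=h_2-h_1$, so that $s$ is a fixed multiple of $m_n(h_1)$. Since $q\rho\geq qs\to\infty$, Corollary~\ref{th:chartM} applies to the restriction of $P$ to height $\min(\rho,1)$. As $M_n(f_n,h_2)\to0$, it shows that $\rho\leq4m_n(h_2)$ for large $n$ and that $P|_{S_{\rho/2}}$ is admissible. Lemma~\ref{th:basic}(iii) then gives $\rho\max_\br P'\to0$. Since $\im w_*\leq\rho-s$, the growth theorem on $D(\re w_*,\rho)$ gives
\[ b<\im P(w_*)\leq\rho P'(\re w_*)\,(\rho/s)^2.\]
Thus $s/\rho\to0$.
\end{proof}

\section{Surgery}\label{sec:surg}

We now replace the dynamics of $f$ near the circle by that of another map $g$. The interpolation between them is not holomorphic, but the disk of Proposition~\ref{th:hole} removes every orbit that meets it. Controlling a Beltrami coefficient by limiting the visits of each orbit to the non-holomorphic region is the principle of Shishikura's quasiconformal surgery \cite{ShiQua}.

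\begin{proposition}\label{th:surg}
Let $0<b<h$ and $\delta>0$. There is $n_0=n_0(b,h,\delta)$ such that the following holds for $n\geq n_0$. Let $f\in\cu(h)$ and $g\in\cu(h')$, where $h'>0$ is arbitrary, and suppose that
\[ 3000\,M_n(f,h)\leq M_n(g,h').\]
Then there is $\tilde f\in\cu(b)$ such that

(i) $|\tilde f-f|<\delta$ on $S_b$,

(ii) $M_n(\tilde f,b)\leq2M_n(f,h)$,

(iii) $\Theta\tilde f=g\Theta$ on $\br$ for some $\Theta\in\ce(\eta(1/q_n))$.
\end{proposition}
\begin{proof}
Put $b_1=(b+h)/2$, and take $P$, $\rho$, $w_*$ and $s$ from Proposition~\ref{th:hole} applied to $b_1<h$. Put $\tau=s/10$ and $y_*=\im w_*$, so that $10\tau\leq y_*\leq\rho-10\tau$. By Proposition~\ref{th:denjoy}, $q\tau\to\infty$ at a rate that depends only on $b$ and $h$. All the estimates below are uniform in $f$ and $g$.

Since $M_n(f,h)\leq1/6000$, Corollary~\ref{th:chartM} gives $\rho\leq2M_n(f,h)$. So by Corollary~\ref{th:Mchart}, $g$ has a chart $P_g$ of the same height $\rho$. Let $E$ and $E_g$ be the errors of the two charts. Choose a smooth even function $\beta:\br\to[0,1]$ with $|\beta'|\leq1/\tau$, equal to $1$ on $[0,y_*-\tau]$ and to $0$ on $[y_*+\tau,\infty)$. On $S_\rho$ put
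\[ G_0(w)=w+\alpha+\bigl(1-\beta(\im w)\bigr)E(w)+\beta(\im w)E_g(w).\]
Then $|G_0-\id-\alpha|\leq v_0$ and $\|DG_0-I\|\leq v_1$ for the subharmonic functions
\[ v_0=|E|+|E_g|,\qquad v_1=|E'|+|E_g'|+v_0/\tau.\]
By Cauchy's formula their horizontal means on $S_{\rho-\tau}$ are $O(1/q^2)$ and $O(1/q^2\tau)$ respectively. By Lemma~\ref{th:shadow}, both $v_0/\tau$ and $v_1$ are $O((q\tau)^{-2})$ on $S_{\rho-2\tau}$. Hence $G_0$ is an orientation preserving diffeomorphism of that strip onto its image.

Define $G:S_h\to\bc$ to be $PG_0P^{-1}$ on $P(S_{y_*+7\tau})$ and $f$ elsewhere. The two maps are injective and agree near the boundary of $P(S_{y_*+7\tau})$, so they send it onto the same set. Thus $G$ is smooth and injective. It commutes with $z\mapsto z+1$ and $z\mapsto\bar z$, and it is holomorphic outside
\[ Z=P\{w:y_*-\tau\leq|\im w|\leq y_*+\tau\}.\]
Lemma~\ref{th:koebe}(iii) gives $|P'|\leq2/\tau$ on $S_{\rho-\tau}$, and therefore
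\begin{equation}\label{eq:close}
|G-f|=O\bigl((q\tau)^{-2}\bigr).
\end{equation}

\begin{lemma}\label{th:escape}
Let $y_*-5\tau\leq|\im w|\leq y_*+5\tau$. For $0\leq j\leq q$ we have $\im G_0^j(w)=\im w+O(1/q)$, and the dilatation of $G^j$ at $P(w)$ is $1+O(1/q\tau)$. For some $j<q$ we have $G^jP(w)\notin S_{b_1}$.
\end{lemma}
\begin{proof}
By (\ref{eq:shadow}) applied to $v_0$, $G_0^j(w)=w+j\alpha+O(1/q)$. By (\ref{eq:sum}) the sum of $v_1$ along this orbit is $O(1/q\tau)$, which bounds the dilatation. The points $j\alpha$ are $2/q$-dense, so the orbit meets $D(w_*,10\tau)+\bz$ or its mirror image. There $|\im P|>b_1$.
\end{proof}

For $z\in\bc$ let $k(z)\in\{0,1,\dots,\infty\}$ be the first time that the $G$-orbit of $z$ lies outside $S_{b_1}$. Let $\nu(z)$ be the Beltrami coefficient of $G^{k(z)}$ at $z$, with $\nu(z)=0$ if $k(z)$ is $0$ or $\infty$. By Lemma~\ref{th:escape} an orbit with $k=\infty$ never meets $Z$. This and the chain rule show that $G^*\nu=\nu$ on $S_{b_1}$. An orbit leaves $S_{b_1}$ fewer than $q$ steps after its first visit to $Z$, so $|\nu|=O(1/q\tau)$.

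We claim that $\nu=0$ on $P(S_{y_*-3\tau})$. One step of $G_0$ changes the height by less than $\tau$. So an orbit from this set that reaches $Z$ must first visit the image of $\{y_*-3\tau\leq|\im w|\leq y_*-2\tau\}$. By Lemma~\ref{th:escape} it then leaves $S_{b_1}$ before it reaches $Z$. This proves the claim.

By the measurable Riemann mapping theorem \cite{AhlLec} there is a quasiconformal homeomorphism $\Phi$ of $\bc$ with Beltrami coefficient $\nu$ that fixes $0$ and $1$. It commutes with $z\mapsto z+1$ and $z\mapsto\bar z$. As $n\to\infty$ its dilatation tends to one, so it tends to the identity uniformly on every strip. The map
\[ \tilde f=\Phi G\Phi^{-1}\]
is holomorphic and injective on $\Phi(S_{b_1})$, which contains $S_b$ for large $n$. Property (i) follows from (\ref{eq:close}) and the compactness of $\cu(h)$.

By the claim, $\Phi P\in\ce(y_*-3\tau)$, and $y_*-3\tau>1/q$. On $\br$ we have $G_0=P_g^{-1}gP_g$. So $\Theta=P_g(\Phi P)^{-1}$ satisfies (iii), by Lemma~\ref{th:koebe}(ii). In particular $\tilde f$ has rotation number $\alpha$.

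Finally, by Lemma~\ref{th:escape} no boundary point of $\Phi P(S_{y_*-4\tau})$ stays in $S_b$ for $q$ steps of $\tilde f$. Hence this region contains the image of every $\chi\in\ce(r)$ that is admissible for $(\tilde f,b)$. Comparing the moduli of the quotient annuli gives $r\leq y_*-4\tau<\rho\leq2M_n(f,h)$, which is (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:width}(i)]
Let $f\in\cu(h)$ be non-linearisable, so that $M_n(f,h)\to0$. Let $g_i$ be conjugates of the given map that converge to $R_\alpha$ on $S_{4a}$, where $a\leq1/2$. Fix $n\geq n_0(b,h,1)$ with $3000M_n(f,h)\leq a$. For large $i$ we have $g_i\in\cu(2a)$ and $M_n(g_i,2a)\geq a$. Now apply Proposition~\ref{th:surg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:crit}]
By Yoccoz's theorem every $\cu(h)$ contains a non-linearisable map, so $m_n(h)\to0$ for all $h$. Theorem~\ref{th:width}(i) shows that (i) implies (ii), and Lemma~\ref{th:koebe}(i) gives the converse. Lemma~\ref{th:basic}(i) shows that (ii) implies (iii).

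Assume (iii) and fix $h$. By Corollary~\ref{th:gain} for $h+1<h+2$, there are arbitrarily large $n$ with $6000\,m_n(h+1)\leq M_n(f,b)$. For such an $n$ choose $f_0\in\cu(h+1)$ with $M_n(f_0,h+1)\leq2m_n(h+1)$. Proposition~\ref{th:surg}, with $f_0$ in place of $f$ and $f$ in place of $g$, gives a conjugate of $f$ in $\cu(h)$.
\end{proof}

\section{Existence}\label{sec:exist}

The examples are limits of infinitely many surgeries. The map inserted at one level will be nearly extremal at a much higher level, where the next surgery takes place. This is possible because neither $n_0$ nor the domain of $\Theta$ in Proposition~\ref{th:surg} depends on the maps involved.

In this section, given $0<b<b_1$, we put $b'=(b+b_1)/2$ and fix a sequence $b_1>b_2>\dots>b'$. The numbers $\epsilon_n=\epsilon_n(b,b')$ are those of Lemma~\ref{th:basic}(ii).

\begin{proposition}\label{th:ind}
Let $0<b<b_1$ and $\delta>0$. There is $N=N(b,b_1,\delta)$ with the following property. Suppose that $0<h_1<h$ and $m_n(h)\to0$, and that $f_1\in\cu(b_1)$ satisfies
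\[ 3000\,M_{n_1}(f_1,b_1)\leq m_{n_1}(h_1)\]
for some $n_1\geq N$. Then there is $f\in\cu(b)$, with $|f-f_1|<\delta$ on $S_b$, that is conjugate to no element of $\cu(h)$.
\end{proposition}
\begin{proof}
Put $\delta_1=\delta/2$ and $N=n_0(b_2,b_1,\delta_1)$, and fix $h_1<h_2<\dots<h$. We construct $f_k\in\cu(b_k)$, $\delta_k>0$ and increasing levels $n_k$ such that
\begin{equation}\label{eq:ind}
n_k\geq n_0(b_{k+1},b_k,\delta_k),\qquad3000\,M_{n_k}(f_k,b_k)\leq\frac1k\,m_{n_k}(h_k).
\end{equation}
This holds for $k=1$. Assume it for $k$, and put $\delta_{k+1}=\min(\delta_k,\epsilon_{n_k})/4$.

For a large $n$, to be fixed below, choose $g\in\cu(h_k)$ with $M_n(g,h_k)\leq2m_n(h_k)$. Whatever $n$ is, $M_{n_k}(g,h_k)\geq m_{n_k}(h_k)$. So Proposition~\ref{th:surg} applies to $f_k$ and $g$ at level $n_k$. It gives $f_{k+1}\in\cu(b_{k+1})$ with $|f_{k+1}-f_k|<\delta_k$ on $S_{b_{k+1}}$ and
\begin{equation}\label{eq:small}
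M_{n_k}(f_{k+1},b_{k+1})\leq\frac1k\,m_{n_k}(h).
\end{equation}
By part (iii) of that proposition and Lemma~\ref{th:basic}(i),
\[ M_n(f_{k+1},b_{k+1})\leq A_k\,m_n(h_k),\qquad A_k=\frac{2}{\kappa(\eta(1/q_{n_k}))\,\kappa(h_k)}.\]
The constant $A_k$ does not depend on $n$, and $m_n(h_k)/m_n(h_{k+1})\to0$ by Corollary~\ref{th:gain}. So if $n_{k+1}=n$ is large enough then (\ref{eq:ind}) holds for $k+1$.

The maps $f_k$ converge uniformly on $S_{b'}$ to some $f\in\cu(b')$, with $|f-f_1|<\delta$ and $|f-f_{k+1}|\leq\epsilon_{n_k}$. By Lemma~\ref{th:basic}(ii) and (\ref{eq:small}),
\[ M_{n_k}(f,b)\leq M_{n_k}(f_{k+1},b')\leq\frac1k\,m_{n_k}(h).\]
If $f$ were conjugate to an element of $\cu(h)$, then $M_n(f,b)/m_n(h)$ would be bounded below by Lemma~\ref{th:basic}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:width}(ii)]
By Lemma~\ref{th:basic}(iv), $m_n(h)\to0$. Choose $b<b_1<h_1<h$. By Corollary~\ref{th:gain} there is $n_1\geq N(b,b_1,1)$ with $0<6000\,m_{n_1}(b_1)\leq m_{n_1}(h_1)$. Apply Proposition~\ref{th:ind} to any $f_1\in\cu(b_1)$ with $M_{n_1}(f_1,b_1)\leq2m_{n_1}(b_1)$.
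\end{proof}

As explained in the introduction, this also completes the proof of Theorem~\ref{th:main}.

\begin{proof}[Proof of Theorem~\ref{th:dense}]
Let $f_1\in\cu(b_1)$ be non-linearisable and let $\delta>0$. Since $\alpha\notin\cb$, we have $m_n(h)\to0$ for each fixed $h$. On the other hand, for each fixed $n$, Lemma~\ref{th:koebe}(i) shows that $m_n(h)=1/2$ for large $h$.

Choose $n_1\geq N(b,b_1,\delta)$ with $3000M_{n_1}(f_1,b_1)\leq1/2$, and then $h_1$ with $m_{n_1}(h_1)=1/2$. Proposition~\ref{th:ind} with $h=2h_1$ gives a map within $\delta$ of $f_1$ that is conjugate to no element of $\cu(h)$. By Theorem~\ref{th:crit} it is not almost reducible.

For the second statement put $\delta_1=\delta/2$. Given a non-linearisable $f_k\in\cu(b_k)$ and $\delta_k$, choose $n_k\geq\max(k,n_0(b_{k+1},b_k,\delta_k))$ with $3000M_{n_k}(f_k,b_k)\leq1/(2k)$. Then choose $h_k>k$ with $m_{n_k}(h_k)=1/2$, and a non-linearisable $g\in\cu(h_k)$. Proposition~\ref{th:surg} gives a conjugate $f_{k+1}\in\cu(b_{k+1})$ of $g$, within $\delta_k$ of $f_k$, such that $M_{n_k}(f_{k+1},b_{k+1})\leq1/k$. By Lemma~\ref{th:basic}(i), $M_n(f_{k+1},b)/m_n(h_k)$ is bounded below. So by Corollary~\ref{th:gain} there is $n_k'>n_k$ with $M_{n_k'}(f_{k+1},b)\geq m_{n_k'}(k)$. Put $\delta_{k+1}=\min(\delta_k,\epsilon_{n_k},\epsilon_{n_k'})/4$ and continue.

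The limit $f\in\cu(b')$ is within $\delta$ of $f_1$. Lemma~\ref{th:basic}(ii), applied in both directions, gives
\[ M_{n_k}(f,b)\leq1/k,\qquad M_{n_k'}(f,b')\geq m_{n_k'}(k)\]
for every $k$. By the first inequality $f$ is not linearisable. By the second it satisfies condition (iii) of Theorem~\ref{th:crit}, so it is almost reducible.
\end{proof}

\end{document}
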